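\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\rb}{\overline\rho}
\newcommand{\tphi}{\widetilde\varphi}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pole}{pole}

\begin{document}
\title[Reductions of crystalline representations]{Reductions of crystalline representations and the Littlewood--Richardson rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
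We determine the regular Hodge--Tate weights of the crystalline lifts of a generic semisimple mod $p$ representation of the absolute Galois group of an unramified $p$-adic field, in every dimension and with no bound on the weights.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Reductions of crystalline representations}
Let $K/\Q_p$ be unramified of degree $f$, and let $n\ge2$. Which semisimple representations $\rb:G_K\to\GL_n(\overline\F_p)$ are reductions of crystalline representations with given Hodge--Tate weights? For small weights the answer comes from Fontaine--Laffaille theory. When consecutive weights differ by at most $p$, the question underlies the Serre weight conjectures of \cite{GHS}. It is posed for arbitrary weights (and $K=\Q_p$) by Bhatt, Gee and Kisin \cite[\S1]{BGK}. In this paper we answer it for all regular weights when $\rb$ is generic.

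The tame characters $\chi_s$ of $I_K$ are indexed by $s\in\Z_{(p)}/\Z$, with $\chi_{1/(p^l-1)}$ a fundamental character of level $l$. Write
\[\rb|_{I_K}\cong\chi_{-x_1}\oplus\dots\oplus\chi_{-x_n}.\]
We say that $\rb$ is \emph{$m$-generic} if $p^j(x_i-x_k)$ has distance at least $m/p$ from $\Z$ for all $i\ne k$ and $j\ge0$.

A \emph{regular Hodge type} $\nu$ consists of a strictly decreasing vector $\nu^{(j)}\in\Z^n$ for each $j\in\Z/f$, where $j$ labels the embeddings of $K$. We put $|\nu|=\sum_{j,i}(\nu^{(j)}_i-\nu^{(j)}_n)$. For $\mu\in\Z^n$ let $V(\mu)$ be the irreducible algebraic representation of $\GL_n(\mathbf C)$ with extremal weight $\mu$. For $y\in\R^n$ and $c\in\R$ write $\fl{y+c}=(\fl{y_i+c})_i$.

\begin{thm}\label{main}
Let $\rb$ be semisimple and $m$-generic, and let $\nu$ be a regular Hodge type. Assume either that $m\ge18nf$, or that $|\nu|\le p^{m/3-2}$. Then the following are equivalent.
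\begin{enumerate}
\item $\rb$ has a crystalline lift of Hodge type $\nu$.
\item There are $y^{(j)}\in\Z_{(p)}^n$, for $j\in\Z/f$, such that $\rb|_{I_K}\cong\bigoplus_i\chi_{-y^{(0)}_i}$ and
\[V(\fl{py^{(j-1)}+c})\subset V(\fl{y^{(j)}+c})\otimes V(\nu^{(j)})\]
for all $j\in\Z/f$ and $c\in\R$.
\end{enumerate}
\end{thm}

Thus $18nf$-genericity suffices for all regular weights at once, and $12$-genericity suffices in every dimension if $|\nu|\le p^2$. Condition (2) is a finite check, since it bounds the $y^{(j)}$, and only $n$ values of $c$ matter for each $j$.

For example, take $K=\Q_p$ and $\nu=(k,0)$. By Pieri's rule, (2) says that $\rb^\vee|_{I_K}$ is one of
\[\omega^{k-j}\oplus\omega^j\ \ \Bigl(0\le j\le\tfrac k{p+1}\Bigr),\qquad
\omega_2^{k-(p-1)j}\oplus\omega_2^{p(k-(p-1)j)}\ \ \Bigl(0\le j\le\tfrac k{p-1}\Bigr).\]
Next take $\nu=(k,1,0)$ with $k\le p^2-2p$. Weyl's inequalities give $0\le\min y<2/p$. So if a $12$-generic sum of three characters has such a lift, then one of the characters is $1$ or $\omega^{-1}$ on inertia.

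\subsection{The construction}
The $(\varphi,\Gamma)$-module of a crystalline representation is a vector bundle on an annulus. It is obtained from a trivial bundle by modifying along the Hodge filtration at one point of each fundamental domain for $\varphi$. Suppose that on the two boundary circles of such a domain the horizontal sections behave like monomials, with exponents $y$ and $py$. The bundle can then be closed up to a bundle on $\mathbf P^1$, modified along three flags at $0$, $1$ and $\infty$. Condition (2) says that this parabolic bundle is trivial for generic flags.

To construct lifts we reverse this procedure, gluing such bundles along Frobenius. For the converse we need a lift whose horizontal sections do behave like monomials, and we find one by moving towards the centre of the deformation space. In both directions we must produce a point of a variety inside a prescribed polydisc. If there were none, then after rescaling, the reduction of the variety would lie in a nilpotent cone and would miss its vertex. This is impossible, because the cone has dimension no larger than the variety.

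The technique of comparing Kisin's dimension formula with a dimension bound in characteristic $p$, so as to recognise a union of irreducible components, is used in \cite{CEGS,EG,LLHLM}. Fuchsian approximations to the crystalline condition and contracting torus actions appear in \cite{LLHLM}. Our nilpotence arguments follow Katz \cite{Katz}, and our bound for the nilpotent cone adapts the isotropy theorem of Laumon and Ginzburg \cite{Lau,Gin}.

\subsection{Serre weights and earlier results}
For $\GL_2(\Q_p)$ the question is answered by the Breuil--M\'ezard conjecture \cite{Kis09,Pas}. In general dimension, Bartlett \cite{Bar} determines the inertial weights of the reduction when the Hodge--Tate weights differ by at most $p$. Le, Le Hung, Levin and Morra \cite{LLHLM} prove Herzig's Serre weight conjecture under a genericity condition given by an inexplicit polynomial. Their results on the Breuil--M\'ezard conjecture, like those of Feng and Le Hung \cite{FLH}, concern generic tame types and weights which are small compared with $p$. Bartlett, Le Hung and Levin \cite{BLHL} treat the weights $(2,1,0)$ over any $p$-adic field.

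The closest result in unbounded weight is \cite[Thm.~1.2]{BGK}, which gives a necessary condition in terms of strong linkage, with no genericity hypothesis. Its authors observe that the condition is sufficient for $\GL_2(\Q_p)$ but not for general $n$. We know of no earlier necessary and sufficient condition in unbounded weight for any $n\ge3$.

\subsection{An outline of the paper}
Section~\ref{s:phi} sets up $(\varphi,\Gamma)$-modules in a basis adapted to $\rb$. Section~\ref{s:P1} contains the geometry on $\mathbf P^1$. We construct lifts in Section~\ref{s:lifts}, and prove the converse for $|\nu|\le p^{m/3-2}$ in Section~\ref{s:centre}. In Section~\ref{s:large} we show that for larger weights the determinant is the only obstruction, and deduce Theorem~\ref{main}.

\subsection{Final comments}
All of our arguments are local. Regularity is used in the two dimension counts. Genericity is used to control small divisors in $p$-adic differential equations and to choose coordinates on the deformation space. We make no claim about irregular weights, ramified $K$, or non-generic $\rb$.

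\subsection{Notation and conventions}\label{ss:notation}

\subsubsection*{Galois theory}
We normalise $v(p)=1$, and put $q=p^f$ and $d=n(n-1)/2$. Our coefficient field $L$ is a finite extension of $\Q_p$, enlarged whenever necessary, with ring of integers $\cO$ and residue field $\F$.

Fix an isomorphism $\sigma_0$ from the residue field of $\overline K$ to $\overline\F_p$, and define $\sigma_j$ by $\sigma_{j+1}^p=\sigma_j$. These label the embeddings of $K$. We set $\chi_s(g)=\sigma_0(g(p^s)/p^s)$. The cyclotomic character has Hodge--Tate weight $-1$. A crystalline character with weights $(c_j)$ then reduces to $\chi_{-t_0}$ on inertia, where $t_j=\sum_{l\ge1}p^{-l}c_{j+l}$, summed in $\R$.

Twisting by such a character and adding $t_j$ to the entries of $y^{(j)}$ preserves Theorem~\ref{main}. \emph{We therefore assume that $\nu^{(j)}_n=0$ for all $j$.} Either hypothesis of the theorem implies that $m\ge6$, which we also assume throughout. Since $p\ge nm$, we have $p\ge13$.

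\subsubsection*{Tensor products}
For a vector space with three decreasing $\Z$-filtrations, the \emph{degree} of a subspace is the sum of the jumps, with multiplicity, of the three induced filtrations. Call the triple \emph{semistable} if the whole space has degree $0$ and all subspaces have degree $\le0$. We use the following results of Klyachko and Knutson--Tao \cite{Kly,KT}; see also \cite{Ful}.
\begin{itemize}
\item[(H1)] $V(\lambda_0)\otimes V(\lambda_1)\otimes V(\lambda_\infty)$ has a nonzero invariant if and only if there is a semistable triple with jumps $\lambda_0,\lambda_1,\lambda_\infty$. The generic such triple is then semistable.
\item[(H2)] The triples of non-increasing spectra of Hermitian matrices $A$, $B$, $A+B$ form a convex cone $\mathcal H$. Its integral points are the dominant triples $(\alpha,\beta,\kappa)$ with $V(\kappa)\subset V(\alpha)\otimes V(\beta)$.
\end{itemize}

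Write $\tr y$ for the sum of the entries of a vector $y$. We call $(y,\mu,\kappa)\in\R^n\times\Z^n\times\R^n$ an \emph{LR triple} if $V(\fl{\kappa+c})\subset V(\fl{y+c})\otimes V(\mu)$ for all $c$. Comparing central characters as $c$ varies shows that $\kappa\equiv y\pmod{\Z^n}$ up to order. Integrating over $c\in[0,1)$ gives
\begin{equation}\label{LRbounds}
\begin{gathered}
\tr\kappa=\tr y+\tr\mu,\\
\min\kappa\ge\min y+\min\mu,\qquad\max\kappa\le\max y+\max\mu.
\end{gathered}
\end{equation}

\section{$(\varphi,\Gamma)$-modules with tame exponents}\label{s:phi}
This section puts standard material into the form that we need.

\subsection{Twisted matrices}
Let $X$ be a Lubin--Tate coordinate on $\widehat{\mathbf G}_m$ with $[p](X)=pX+X^p$. Put $u=X^{p-1}$ and $Q=u+p$. Taking invariants under $\mu_{p-1}\subset\Z_p^\times$, we regard $(\varphi,\Gamma)$-modules as modules over rings of series in $u$. Here $\Gamma=1+p\Z_p$, with generator $\gamma=1+p$, and we let $H$ be the kernel of $G_K\to\Gamma$.

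We have $\varphi(u)=u^p(1+p/u)^{p-1}$. The formal group law is
\[X+Y+\frac{X^p+Y^p-(X+Y)^p}{p-p^p}+(\text{terms of degree}\ge2p-1),\]
and $\gamma(X)$ is obtained by putting $Y=XQ$. Hence
\begin{equation}\label{gamma}
\gamma(X)/X\equiv1+u-u^2\pmod{(p,u^3)},\qquad\gamma(u)/u=1+Q\eta,
\end{equation}
with $\eta\in\Z_p[[u]]$ and $\eta\equiv-1\pmod{(p,u)}$. Binomial series extend $\varphi$ and $\gamma$ to the powers $u^s$ with $s\in\Z_{(p)}$.

For a series with scalar, vector or matrix coefficients put
\[v_r\Bigl(\sum F_su^s\Bigr)=\min_s\,(v(F_s)+rs).\]
We say that $F$ is \emph{analytic on} an interval $J$ if it converges for $v(u)\in J$. Then $v_r(F)$ is concave in $r$, and its slope is the exponent of the dominant monomial. For $0<r<1$ we have $v_r(\varphi F)=v_{pr}(F)$ and $v_r(\gamma F-F)\ge v_r(F)+r$. We write $\theta=u\,d/du$.

Let $I=\Z/f\times\{1,\dots,n\}$, a union of $f$ \emph{blocks}. Let $x\in\Z_{(p)}^I$ have $j$th block $x^{(j)}=p^j(x_1,\dots,x_n)$ for $0\le j<f$. There is a unique permutation $w$ of $I$ which takes block $j$ to block $j+1$ and satisfies $x_{w(i)}\equiv px_i\pmod\Z$.

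A column of series is \emph{twisted} if the exponents in its $i$th entry lie in $x_i+\Z$. A matrix is \emph{twisted} if it is block diagonal and the exponents in its $(i,k)$ entry lie in $x_i-x_k+\Z$. An exponent is \emph{divisible} if it lies in $p\Z_{(p)}$. By genericity, constant twisted matrices are diagonal, and the exponents allowed in any one column of a twisted matrix (which include $0$) are at least $m/p$ apart. The divisible exponents allowed in position $(w(i),w(k))$ are $p$ times the exponents allowed in position $(i,k)$. In particular, nonzero divisible exponents have absolute value at least $m$.

Since $\rb$ is tame, its $(\varphi,\Gamma)$-module is the space of twisted columns over $\F$, with $\gamma$ acting entrywise and with Frobenius $\xi\mapsto A_0\varphi(\xi)$. Here $A_0$ is a constant monomial matrix with underlying permutation $w$. Lift $A_0$ to a monomial matrix over $\cO$, and put $\tphi(F)=A_0\varphi(F)A_0^{-1}$ for twisted matrices $F$.

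By the equivalence of Fontaine and Dee \cite{Dee}, a deformation of $\rb$ together with a lift of the basis is given by operators $\xi\mapsto A\varphi(\xi)$ and $\xi\mapsto G\gamma(\xi)$. Here $A=(1+a)A_0$ and $G=1+g$, where $a,g$ are twisted and have coefficients in the maximal ideal. The two operators commute if and only if
\begin{equation}\label{comm}
\tphi(g)-g-(\gamma-1)a=g\gamma(a)-a\tphi(g).
\end{equation}

\begin{defn}
For $y\in x+\Z^I$ define $\kappa\in x+\Z^I$ by $\kappa_{w(i)}=py_i$. We call $y$ a \emph{solution} if each $(y^{(j)},\nu^{(j)},\kappa^{(j)})$ is an LR triple.
\end{defn}

Condition (2) of Theorem~\ref{main} says exactly that a solution exists. By \eqref{LRbounds}, the entries of $y$ and $\kappa$ then lie in $[0,2|\nu|]$.

\subsection{Period matrices}
Let $D=\bigoplus_jD_j$ be a filtered $\varphi$-module of Hodge type $\nu$, with $L$-linear Frobenius $\Phi:D_j\to D_{j+1}$. Put $Q_l=\varphi^l(Q)$. It has $p^l$ zeros, all simple and of valuation $p^{-l}$.

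A \emph{period matrix} for $D$ on $J$ is a linear map $Z$ from $D$ to twisted columns analytic on $J$, taking $D_j$ to block $j$, with the following two properties. It is invertible away from the zeros of the $Q_l$. Near each zero of $Q_l$, the columns of $Z^{-1}$ are a basis of the lattice generated by $\sum_iQ_l^{-i}\Phi^l(\Fil^iD)$.

\begin{thm}[Berger \cite{Ber02,Ber08}]\label{berger}
Let $A=(1+a)A_0$ be as above, over $\cO$, and overconvergent.
\begin{enumerate}
\item Suppose that $G$ is overconvergent and that $(A,G)$ defines a crystalline representation $V$ of type $\nu$. Then $D_{\mathrm{cris}}(V)$ has a period matrix on some $(0,r]$ with $A\varphi(Z)=Z\Phi$ and $G\gamma(Z)=Z$.
\item Suppose that $D$ has a period matrix on some $(0,r]$ with $A\varphi(Z)=Z\Phi$. Then $D=D_{\mathrm{cris}}(V)$ for a crystalline $V$, and $A$ defines the $\varphi$-module of an $H$-stable lattice in $V$.
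\end{enumerate}
\end{thm}

This is the matrix form of Berger's theorem that the $(\varphi,\Gamma)$-module over the Robba ring attached to $D$ is \'etale exactly when $D$ is admissible, and is then $D^\dagger_{\mathrm{rig}}(V)$. For the labelling of embeddings, we have composed the usual map into the period rings with $\varphi^{-1}$, so that $Q$ generates the kernel of the map to $\mathbf C_p$.

\section{Vector bundles on the projective line}\label{s:P1}
In this section we work with a single block, and with a coordinate $z$ on $\mathbf P^1$. We attach to each LR triple a Fuchsian system with trivial monodromy and integral coefficients.

\subsection{Three filtrations}
Let $D$ be a vector space over an algebraically closed field of characteristic $0$, with filtrations $F_0,F_1,F_\infty$. Let $E(D)$ be the modification of $D\otimes\cO_{\mathbf P^1}$ whose lattice at $t\in\{0,1,\infty\}$ is generated by $\sum_iz_t^{-i}F_t^i$, where $z_t$ is a uniformiser. Its degree is the degree of $D$.

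The next proof combines Schofield's dimension count for generic homomorphisms with a theorem of Eisenbud and Harris. Compare also Belkale's determinantal invariants \cite{Bel}.

\begin{prop}\label{generic}
If $E(D)$ has degree $0$ and $H^0(E(D)(-1))=0$, then $D$ is semistable. Conversely, if the generic triple with given jumps is semistable, then $E(D)$ is trivial for the generic triple.
\end{prop}
\begin{proof}
The first claim follows from Riemann--Roch, applied to $E(U)\subset E(D)$ for subspaces $U\subset D$.

For the second, choose $J$ such that all jumps lie in $(-J,J)$. Let $P$ be the space of rational functions with poles of order at most $J$ at $0$ and $1$, of order at most $J-1$ at $\infty$, and no other poles. It has dimension $3J$. Define $F_t^iP$ by $\ord_t\ge i$ for $t=0,1$, and by $\ord_\infty\ge i+1$ for $t=\infty$. The space $\Hom(D,P)$ of filtered maps is $H^0(E(D)^\vee(-1))$, so it is enough to show that it vanishes.

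Using the steps $F_t^i$ with $|i|\le J$, regard $D$ and $P$ as representations of a star-shaped quiver, with dimension vectors $\alpha$ and $\beta$. As $F^i_tP$ has codimension $i+J$, the Euler form satisfies $\langle U,P\rangle=-\deg U$ for each subrepresentation $U$ of $D$. Write $\alpha'\hookrightarrow\alpha$ if the generic representation of dimension $\alpha$ has a subrepresentation of dimension $\alpha'$. By \cite[Thm.~5.4]{Sch},
\[\max_{\alpha'\hookrightarrow\alpha,\ \beta'\hookrightarrow\beta}-\langle\alpha',\beta-\beta'\rangle=\max_{\alpha'\hookrightarrow\alpha}-\langle\alpha',\beta\rangle.\]
By semistability the right side is $0$.

Let $\mathrm{Gr}_\delta(P)$ be the variety of subrepresentations of dimension $\delta$. We claim that if it is nonempty, then it has dimension at most $\langle\delta,\beta-\delta\rangle$, and $\delta\hookrightarrow\beta$. Let $\mathcal F$ be the variety of triples of full flags in the space $P$, and let $\mathcal G\to\mathcal F$ be the family of varieties $\mathrm{Gr}_\delta$. Choosing the subrepresentation first exhibits $\mathcal G$ as an iterated Grassmann bundle, irreducible of dimension $\dim\mathcal F+\langle\delta,\beta-\delta\rangle$.

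Stratify $\mathcal G$ by the three Schubert positions of the central subspace. Each stratum has fibres of constant dimension over the family of intersections of the three Schubert cells. The flags of $P$ are osculating flags of a rational normal curve, so for $P$ these intersections are empty or of the expected dimension \cite[Thm.~2.3]{EH}. Thus $\dim\mathrm{Gr}_\delta(P)\le\dim\mathcal G-\dim\mathcal F$. A nonempty fibre of this dimension forces $\mathcal G\to\mathcal F$ to be dominant, which proves the claim.

Now let $\delta$ be the dimension vector of the image of a generic map from a generic $D$ to $P$. Then $\alpha-\delta\hookrightarrow\alpha$ and $\delta\hookrightarrow\beta$. The variety of representations of dimension $\alpha$ equipped with a surjection onto a fixed representation of dimension $\delta$ has dimension $\dim\mathrm{Rep}(\alpha)+\langle\alpha,\delta\rangle$. Therefore
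\[\dim\Hom(D,P)\le\langle\alpha,\delta\rangle+\langle\delta,\beta-\delta\rangle=\langle\alpha,\beta\rangle-\langle\alpha-\delta,\beta-\delta\rangle\le0.\qedhere\]
\end{proof}

We will apply this as follows. Let $y,\kappa\in\Z_{(p)}^n$, let $C_0,C_\infty$ be isomorphisms from $D$ to the space of columns of length $n$, and let $\Fil$ be a filtration of $D$ with jumps $\mu$. Consider rational sections $\delta$ of $D\otimes\cO_{\mathbf P^1}$ which are regular away from $0,1,\infty$ and lie in the lattice defined by $\Fil$ at $1$. Let $\ord\delta$ be the least exponent of $z^yC_0\delta$ at $0$, and let $\deg\delta$ be the greatest exponent of $z^\kappa C_\infty\delta$ at $\infty$. Here $z^y$ and $z^\kappa$ are diagonal matrices. For $c\in\R$, the conditions
\begin{equation}\label{Ec}
\ord\delta\ge-c,\qquad\deg\delta<1-c
\end{equation}
define a bundle $E_c$ of the form $E(D)$, with jumps $\fl{y+c}$, $\mu$ and $-\fl{\kappa+c}$. The sections of $E_c(-1)$ are the $\delta$ with $\deg\delta<-c\le\ord\delta$.

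\subsection{Nilpotent cones}
Let $\mathfrak B$ be the $n^2$-dimensional affine space of twisted $n\times n$ matrices $b(z)=\sum_{0\le e<1}b_ez^e$. In characteristic $p$ we have $(z^2\,d/dz)^p=0$, so the operator $(b-z^2\,d/dz)^p$ is multiplication by a matrix.

\begin{lem}\label{cone}
Over $\overline\F_p$, the closed subsets
\[\mathcal N=\{b:b(z)\text{ is nilpotent}\},\qquad\mathcal C=\{b:(b-z^2\,d/dz)^p\text{ is nilpotent}\}\]
of $\mathfrak B$ have dimension at most $d$. The second is stable under $b_e\mapsto t^{1-e}b_e$.
\end{lem}
\begin{proof}
The last claim follows by rescaling $z$. As a polynomial in the entries of the $b_e$, the matrix $(b-z^2\,d/dz)^p$ has top degree part $b(z)^p$. The asymptotic cone of $\mathcal C$ therefore lies in $\mathcal N$, and it suffices to treat $\mathcal N$.

We may suppose that $1>x_1>\dots>x_n\ge0$. Then $z^{-x}bz^x=B(z)=B_++zB_-$, with $B_+$ upper triangular and $B_-$ strictly lower triangular. On $\mathcal N$ the matrix $B_+$ is strictly upper triangular. Let $W$ be an irreducible component of $\mathcal N$, with function field $F$. Choose $g\in\GL_n(F(z))$ with $g^{-1}Bg$ strictly upper triangular. For an $\overline\F_p$-derivation $\partial$ of $F$, extended by $\partial z=0$, put
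\[t(z)=\tr(B\,\partial g\,g^{-1}).\]

This function is unchanged if $g$ is multiplied on the right by an upper triangular matrix. In this way we can make $g$ regular and invertible at any one place, so $t$ is a polynomial. By the Bruhat decomposition we can also make $g(0)$ an upper triangular matrix times a permutation matrix. Then $\partial g\,g^{-1}$ is upper triangular at $0$, so $t(0)=0$. The same argument with lower triangular matrices shows that $t/z$ vanishes at $\infty$. Hence $t=0$.

Now make $g$ regular and invertible at $z=1$. The flag $g(1)$ and the matrix $B(1)$ define a rational map from $W$ to the cotangent bundle of the flag variety. It is birational onto its image, because $B(1)$ determines $B$. The equation $t(1)=0$ says that the Liouville form vanishes on the image. The image is therefore isotropic, and $\dim W\le d$.
\end{proof}

We use these bounds through the following lemma. Give the coordinates $t_i$ of an affine space positive rational weights $k_i$. Put $\sigma(t)=\min_iv(t_i)/k_i$, and let $\mathbf B_\sigma$ be the polydisc where $\sigma(t)\ge\sigma$. For $t\ne0$, the \emph{leading part} of $t$ is the reduction of $(\pi^{-k_i}t_i)_i$, where $v(\pi)=\sigma(t)$. It is nonzero, and well defined up to weighted scaling.

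\begin{lem}\label{centre}
Let $\sigma_1\le\sigma_0$ be rational. Let $\mathcal X$ be a nonempty closed analytic subset of $\mathbf B_{\sigma_1}$, all of whose components have dimension at least $N$. Suppose that the leading parts of the points of $\mathcal X\setminus\mathbf B_{\sigma_0}$ lie in a closed subset $C$ of dimension at most $N$ which is stable under weighted scaling. Then $\mathcal X$ meets $\mathbf B_{\sigma_0}$.
\end{lem}
\begin{proof}
By \cite[7.3.4, Lemma 7]{BGR}, the function $\sigma(t)$ attains a maximum $\sigma\le\infty$ on $\mathcal X$. Suppose that $\sigma<\sigma_0$, and rescale $\mathbf B_\sigma$ to be the unit polydisc. Reduction of affinoids is surjective on points, and preserves dimension and finiteness of morphisms \cite[\S\S6.3, 7.1.5]{BGR}. So the reductions of the points of $\mathcal X\cap\mathbf B_\sigma$ form a closed subset of dimension at least $N$. This subset consists of leading parts, so it contains a component of $C$ but not the origin. However, every component of $C$ is stable under scaling and so contains the origin.
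\end{proof}

\subsection{Integral Fuchsian systems}

\begin{prop}\label{fuchs}
Let $(y,\mu,\kappa)$ be an LR triple with $y\equiv\kappa\equiv x\pmod{\Z^n}$ and $\mu_1>\dots>\mu_n\ge0$. There is a matrix $Z$ over $\overline\Q_p$, whose columns are twisted Laurent polynomials, with the following properties.
\begin{enumerate}
\item $Z$ is invertible for $z\ne0,1,\infty$, and at $z=1$ the columns of $Z^{-1}$ generate the lattice defined by a filtration with jumps $\mu$.
\item Near $0$ we have $Z=(1+h_0)z^yC_0$, and near $\infty$ we have $Z=(1+h_\infty)z^\kappa C_\infty$. Here $C_0,C_\infty$ are constant and invertible, the exponents of $h_0$ are positive, and those of $h_\infty$ are negative.
\item The matrix $N=-z\frac{dZ}{dz}Z^{-1}$ equals $-\kappa+b/(z-1)$, where $b\in\mathfrak B$ has integral coefficients.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $C_0,C_\infty,\Fil$ generically. By (H1) and Proposition~\ref{generic}, all the bundles $E_c$ of \eqref{Ec} are trivial. Evaluating sections of $E_{-y_i}$ at $\infty$, we find a unique $\delta_i$ with $\ord\delta_i\ge y_i$ and
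\[z^\kappa C_\infty\delta_i=z^{y_i}e_i+(\text{lower terms}),\]
where $e_i$ is the $i$th standard vector. Since no $E_c(-1)$ has a nonzero section, $\ord\delta_i=y_i$.

Let $Y$ have columns $z^{-y_i}\delta_i$. By \eqref{LRbounds}, the least and greatest exponents of $(z-1)^{\tr\mu}\det Y$ both equal $-\tr y$, so it is a monomial. Thus $Z=Y^{-1}$ satisfies (1) and (2), after rescaling the rows of $C_0$. It is a Laurent polynomial because $\mu_n\ge0$.

The matrices satisfying (1) and (2) form a constructible set. Each of them determines three full flags, by the orders of its column combinations at $0,1,\infty$. We have just shown that generic triples of flags occur, and rescaling the rows of $Z$ does not change the flags. So this set has dimension at least $3d+n$.

For each such $Z$, the twisted matrix $N$ has a simple pole at $1$, has nonnegative exponents at $0$, and tends to $-\kappa$ at $\infty$. Hence $N=-\kappa+b/(z-1)$ with $b\in\mathfrak B$. Since $b$ determines $Z$ up to right multiplication by a constant matrix, the matrices $b$ form a constructible set of dimension at least $3d+n-n^2=d$. Choose in it an irreducible locally closed subset $U$ of dimension at least $d$.

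Suppose that $b\in U$ is not integral, and let $\pi$ be a coefficient of $b$ of least valuation. The operator $z\,d/dz+N$ is conjugate by $Z$ to $z\,d/dz$, so it is power bounded for the Gauss norm on $|z|=1$. After division by $\pi$ it is topologically nilpotent, and its reduction is multiplication by $\overline{b/\pi}/(z-1)$. So the leading part of $b$, with all weights equal to $1$, lies in $\mathcal N$.

As $U$ is $p$-adically dense in its Zariski closure $\overline U$, the same holds on $\overline U$. Lemmas~\ref{cone} and~\ref{centre}, applied in a large polydisc, show that $\overline U$ has an integral point. By density again, so does $U$.
\end{proof}

\section{The construction of crystalline lifts}\label{s:lifts}
We now glue the systems of Proposition~\ref{fuchs}. This requires a bound for the denominators of $h_0$ and $h_\infty$.

\subsection{Non-resonant solutions}

\begin{defn}\label{nonres}
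A solution $y$ is \emph{non-resonant} if, for every $k\in I$, every $S>0$ and each choice of sign, we have
\[\sum(1+v(e))\le pS/3.\]
The sum is over pairs $(i,e)$, with $i$ in the block of $k$ and $e\in\Z$, such that $0<|e|\le2|\nu|$ and $0<\pm(e+y_i-y_k)\le S$.
\end{defn}

\begin{lem}\label{small}
If $|\nu|\le p^{m/3-2}$, then every solution is non-resonant.
\end{lem}
\begin{proof}
By genericity the sum has at most $pS/m$ terms, and each term is at most $m/3$.
\end{proof}

\subsection{Gluing along Frobenius}

\begin{thm}\label{suff}
If there is a non-resonant solution $y$, then $\rb$ has a crystalline lift of type $\nu$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{fuchs} in each block, and let $Z$ be the resulting block diagonal matrix. We first estimate $h_0$ and $h_\infty$.

Write $1+h_0=\sum H_sz^s$ and $N+y=\sum_{s>0}N_sz^s$ near $0$. The $N_s$ are integral, and the differential equation for $Z$ gives
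\[(s-y_i+y_k)(H_s)_{ik}=-\sum_{0<s'\le s}(N_{s'}H_{s-s'})_{ik}.\]
The factor $e=s-y_i+y_k$ is an integer. If $e=0$ and $s>0$, we can make $(H_s)_{ik}=0$ by multiplying $C_0$ by an elementary matrix; we do this in order of increasing $s$. All exponents of $Z$ lie in $[0,2|\nu|]$. So if $(H_s)_{ik}\ne0$ and $s>0$, then $s+y_k$ lies in this interval and $0<|e|\le2|\nu|$. Induction within column $k$, together with non-resonance, now gives $v(H_s)\ge-ps/3$.

At $\infty$ the corresponding factor in position $(w(i),w(k))$ is the integer $s-py_i+py_k$. It is either a unit, or of the form $pe$ with $s=p(e+y_i-y_k)$. The same argument shows that the coefficient of $z^s$ in $h_\infty$ has valuation at least $-|s|/3$.

Put $z=-u/p$, and absorb fractional powers of $-p$ into $C_0$ and $C_\infty$. Since $1/2>1/3$ and $p/2-1>p/3$, our estimates give
\[v_{1/2}(h_\infty)>0,\qquad v_{p/2}(h_0)>0.\]
Let $D=L^I$, with the filtration from Proposition~\ref{fuchs}(1) and with $\Phi=C_\infty^{-1}A_0C_0$. Then $Z$ is a period matrix on $(1/p,\infty)$. As $u^\kappa A_0=A_0u^{py}$, we have
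\[Z\Phi\varphi(Z)^{-1}=(1+h_\infty)A_0(1+p/u)^{-(p-1)y}\varphi(1+h_0)^{-1}=(1+a)A_0.\]
Here $a$ is twisted, and $v_r(a)>0$ on a closed neighbourhood $J\subset(1/p,1)$ of $1/2$.

Next we find twisted matrices $h$, with positive exponents, and $a'$, with nonpositive exponents, such that
\[h+a'=a+(1+a)\tphi(h)-ha'.\]
For such $h$ we have $v_r(\tphi h)=v_{pr}(h)\ge v_r(h)+(p-1)rm/p$. The contraction mapping theorem therefore gives a solution with $v_r(h),v_r(a')>0$ on $J$.

Put $A'=(1+a')A_0$ and $Z'=(1+h)^{-1}Z$, so that $A'\varphi(Z')=Z'\Phi$ on $J$. The matrix $Z'$ is a period matrix on $[\min J,\infty)$. The matrix $A'$ is analytic and invertible on $(0,\max J]$, and is integral with reduction $A_0$. The formula $Z'=A'\varphi(Z')\Phi^{-1}$ thus extends $Z'$ to a period matrix on $(0,\infty)$.

By Theorem~\ref{berger}(2) there is a crystalline $V$ of type $\nu$ with $\overline V^{\mathrm{ss}}|_H\cong\rb|_H$. Since $H$ surjects onto the tame quotient of $G_K$, we have $\overline V^{\mathrm{ss}}\cong\rb$. After a ramified extension of $L$, some $G_K$-stable lattice in $V$ has semisimple reduction.
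\end{proof}

\section{Crystalline lifts near the centre of the deformation space}\label{s:centre}
We turn to the converse. We choose weighted coordinates on the deformation space, show that a nonempty crystalline locus meets $\mathbf B_1$, and read off a solution from a point of the intersection.

\subsection{Coordinates}
Call a twisted matrix $a$ \emph{normalised} if its nonzero exponents are negative and not divisible. Over $\F$, every twisted Laurent series is uniquely the sum of a normalised matrix and a matrix $(\tphi-1)h$, where $h$ has no constant term. It follows that a basis in which $a$ is normalised lifts along any small extension of Artinian coefficient rings. The lift is unique up to a constant diagonal matrix.

Write $\pole(F)$ for the negative of the least exponent of $F$, and put
\[\mathcal L(a,g)=\tphi(g)-g-(\gamma-1)a.\]

\begin{lem}\label{linear}
Let $a,g$ be twisted Laurent polynomials with negative exponents and with coefficients in an $\cO/p$-module. Suppose that $a$ is normalised. If $g=0$, then $\pole\mathcal L(a,g)=\pole(a)-1$. If $g\ne0$, then
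\[\pole\mathcal L(a,g)\ge\max\bigl(\pole(a)-2,\ p\pole(g)-1\bigr)\ge m-1.\]
\end{lem}
\begin{proof}
Put $P=\pole(a)$ and $P'=p\pole(g)$. By \eqref{gamma}, $(\gamma-1)a$ has pole order $P-1$, while $\tphi(g)-g$ has pole order $P'$. So we need only treat the case that $g\ne0$ and $P=P'+1$.

Consider the coefficient of $u^{2-P}$. This exponent is not divisible, so it does not occur in $\tphi(g)$. It does not occur in $g$, since $P'-1>P'/p$. As $a$ has no term in $u^{-P'}$, only the leading term of $a$ contributes. Since $P\equiv1\pmod p$, \eqref{gamma} gives $\gamma(u^{-P})=u^{-P}(1+u-u^2+\cdots)$. The coefficient is therefore $a_{-P}\ne0$.
\end{proof}

Consider the functor of pairs $(a,g)$ which define a deformation of $\rb$ and have $a$ normalised. We call the entries of $a_0$, and of $g_e$ for $0\le e<1$, the \emph{coordinates}. By \eqref{comm} and Lemma~\ref{linear}, a tangent vector whose coordinates vanish is zero. The functor commutes with fibre products, so it is pro-represented by a quotient $\Lambda$ of the power series ring over $\cO$ in the coordinates. The pair $(0,0)$ is an $\cO$-point, so every coefficient of the universal pair lies in the ideal generated by the coordinates.

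The functor of framed deformations with a normalised basis is formally smooth of relative dimension $n^2$ over $\Lambda$, and of relative dimension $nf$ over the framed deformation ring. By \cite[Thm.~3.3.8]{Kis08}, the crystalline locus of type $\nu$ in the generic fibre of the framed deformation space is Zariski closed, and is empty or equidimensional of dimension $n^2+fd$. Hence the crystalline points of $\Lambda$ of type $\nu$ form a closed analytic subset $\mathcal X^\nu$ of the open unit polydisc, which is empty or equidimensional of dimension $nf+fd$.

We give the entries of $a_0$ weight $1$, and those of $g_e$ weight $1-e$. All of these weights are at least $m/p$.

\begin{lem}\label{est}
Let $(a,g)$ be an $\cO$-point of $\Lambda$ in $\mathbf B_\sigma$, where $0<\sigma\le1$. Then $a$ is analytic with $v_r(a)>0$ on $(0,\sigma m/2p)$, and $g$ is analytic on $(0,\sigma m/2)$. Moreover
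\[v_\sigma\Bigl(g-\sum_{0\le e<1}g_eu^e\Bigr)>\sigma.\]
\end{lem}
\begin{proof}
Put $\vartheta=\sigma m/p$, and let $\mathfrak a_k\subset\cO$ be the ideal of elements of valuation at least $k\vartheta$. Then $p$ and all coefficients of $a$ and $g$ lie in $\mathfrak a_1$. We first show by induction on $k\ge1$ that
\begin{equation}\label{ind}
\pole(a)\le2k-1\quad\text{and}\quad p\pole(g)\le2k-2\qquad\text{modulo }\mathfrak a_{k+1}.
\end{equation}
For $k=1$, let $a',g'$ be the parts of $a,g$ with negative exponents. By \eqref{comm}, $\pole\mathcal L(a',g')\le0$ modulo $\mathfrak a_2$, and we apply Lemma~\ref{linear}.

For $k\ge2$, let $a'$ consist of the terms of $a$ with pole order greater than $2k-3$, and $g'$ of the terms of $g$ with pole order greater than $(2k-4)/p$. By induction their coefficients lie in $\mathfrak a_k$. We claim that modulo $\mathfrak a_{k+1}$ all terms of \eqref{comm} other than $\mathcal L(a',g')$ have pole order at most $2k-3$. A product of terms which first appear at stages $i$ and $i'$, with $i+i'\le k$, has pole order at most $(2i-1)+(2i'-2)$. A term of $\tphi(g)$ involving $(p/u)^l$, with $l\ge1$, has pole order at most $2(k-l)-2+l$. The claim is clear for the remaining linear terms. Lemma~\ref{linear}, applied to $\mathfrak a_k/\mathfrak a_{k+1}$, now gives \eqref{ind}.

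Thus for $s>0$ we have
\[v(a_{-s})\ge\vartheta(s+1)/2,\qquad v(g_{-s})>\sigma ms/2.\]
This gives the claims about convergence and about $v_r(a)$. It also gives $v(g_{-s})>\sigma(1+s)$ for $s\ge1$. The terms of $g$ with exponent at least $1$ have $v_\sigma>\sigma$, so it remains to prove that $v(g_{-s})>2\sigma$ for all $s>0$.

Call a term of valuation $t\le2\sigma$ \emph{bad} if it is a term of $g$ with negative exponent, or a term $a_{-s}u^{-s}$ of $a$ with $\sigma s>t$. Suppose that bad terms exist, and let $t$ be the least of their valuations. Work modulo elements of valuation greater than $t$, and let $a',g'$ be the sums of the bad terms. Products involving $a'$ or $g'$ then vanish. The other terms of $a$ have $v_\sigma\ge0$, and the other terms of $g$ have nonnegative exponents and $v_\sigma\ge\sigma$. So \eqref{comm} shows that $\mathcal L(a',g')$ is represented by a series with $v_\sigma\ge\sigma$. That is,
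\[\pole\mathcal L(a',g')\le t/\sigma-1\le1.\]
Lemma~\ref{linear} gives $g'=0$ and $\pole(a')\le t/\sigma$, a contradiction.
\end{proof}

\subsection{Moving towards the centre}

\begin{prop}\label{move}
If $\mathcal X^\nu$ is nonempty, then it meets $\mathbf B_1$.
\end{prop}
\begin{proof}
Take a point of $\mathcal X^\nu\cap\mathbf B_\sigma$, with $0<\sigma\le1$, and let $Z$ be the period matrix of Theorem~\ref{berger}(1). For $r<1$, $\varphi$ is a finite flat cover of the annulus $(0,pr]$ by the annulus $(0,r]$. Using the trace for this cover, the equation $\varphi(Z)=A^{-1}Z\Phi$ and Lemma~\ref{est} extend $Z$ step by step to a period matrix on $(0,\sigma m/2)$. It still satisfies $G\gamma(Z)=Z$.

Suppose now that $\sigma<1$ is rational. Choose $\pi$ with $v(\pi)=\sigma$, and put $z=u/\pi$. We work over the completed field of functions for the Gauss norm $v_\sigma$. By \eqref{gamma}, the operator $(\gamma-1)/\pi$ reduces to $-z^2\,d/dz$, whose $p$th power is zero. It is therefore topologically nilpotent, and so is its conjugate $(G\gamma-1)/\pi$ by $Z$.

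By Lemma~\ref{est}, this conjugate reduces to $b-z^2\,d/dz$, where $b_e$ is the reduction of $\pi^{e-1}g_e$. Hence each block of $b$ lies in the set $\mathcal C$ of Lemma~\ref{cone} for that block. The leading parts of the points of $\mathcal X^\nu\setminus\mathbf B_1$ thus lie in the product of these $f$ sets with $\mathbf A^{nf}$. This product has dimension at most $fd+nf$, and Lemma~\ref{centre} applies.
\end{proof}

\subsection{The exponents of a central lift}

\begin{thm}\label{nec}
Suppose that $|\nu|\le p^{m/3-2}$. If $\rb$ has a crystalline lift of type $\nu$, then there is a solution.
\end{thm}
\begin{proof}
By Proposition~\ref{move} we may choose the lift in $\mathbf B_1$. Let $D$ be its filtered $\varphi$-module, and let $Z$ be its period matrix on $(0,m/2)$. By Lemma~\ref{est} we have $v_r(g)>r$ for $0<r<1$, and
\begin{equation}\label{period}
v_{r/p}(Z\Phi\varphi(\delta))=v_r(Z\delta)
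\end{equation}
for $0<r<1$ and all $D$-valued rational functions $\delta$.

\emph{Step 1: a differential equation.} We work on $J=[1/6,5/6]$. Both $\gamma-1$ and $G\gamma-1$ increase $v_r$ by at least $r>1/(p-1)$, so $\log\gamma$ and $\log(G\gamma)$ converge. By \eqref{gamma} we have $\log\gamma=\lambda\theta$, for a unit $\lambda$ with $v_r(\lambda)=r$. Since $v_r(g)>r$, we have $\log(G\gamma)=\lambda(\theta+N)$, with $N$ twisted and $v_r(N)>0$ on $J$. Thus $(\theta+N)Z=0$.

The operator $\theta$ is an isometry on series with no divisible exponents. By the contraction mapping theorem, we can solve
\[N'-\theta h=N+Nh-hN',\]
with $v_r(h),v_r(N')>0$ on $J$, where $N'$ has only divisible exponents and $h$ has none. Then $Z'=(1+h)^{-1}Z$ satisfies $(\theta+N')Z'=0$.

The constant term $N'_0$ is diagonal and has positive valuation. The other exponents of $N'$ have absolute value at least $m$. Comparing with the two ends of $J$, we get $v_{1/2}(N'-N'_0)>m/3$. Fix an irrational $r$ close to $1/2$ with $v_r(N'-N'_0)>m/3$.

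For nonzero $\delta\in D_j$, the column $Z\delta$ has a unique dominant monomial $u^se_i$ for $v_r$. This is also the dominant monomial of $Z'\delta$, so the differential equation gives
\begin{equation}\label{close}
v\bigl(s+(N'_0)_{ii}\bigr)>m/3.
\end{equation}
The members of an orthogonal basis of $D_j$ for $v_r(Z\,\cdot\,)$ have distinct dominant monomials. So exactly $n$ dominant monomials occur in each block.

\emph{Step 2: a bound for the exponents.} Let $s_{\min}$ be the least dominant exponent at $r$. By \eqref{period}, the least dominant exponent at $r/p$ is $ps_{\min}$. Concavity gives $ps_{\min}\ge s_{\min}$, so $s_{\min}\ge0$.

Let $\Psi(t)$ be the valuation of a fixed generator of $\det_LD$ for the norm induced by $v_t(Z\,\cdot\,)$. It is a minimum of affine functions of $t$, indexed by $nf$-tuples of monomials, so it is concave. Its slope at $r$ is the sum of the $nf$ dominant exponents. By \eqref{period} and weak admissibility,
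\[\Psi(r)-\Psi(r/p)=v({\det}_L\Phi)=|\nu|.\]
The slope at $r$ is therefore at most $|\nu|/(r-r/p)\le3|\nu|$, and all dominant exponents lie in $[0,3|\nu|]$.

Two exponents attached to the same $e_i$ differ by an integer, whose valuation exceeds $m/3$ by \eqref{close}. Since $3|\nu|<p^{m/3}$, they are equal. Hence there is exactly one dominant monomial $u^{\kappa_i}e_i$ for each $i\in I$, and
\begin{equation}\label{mono}
Z=(1+h')u^\kappa C_\infty,\qquad v_r(h')>0,
\end{equation}
for some isomorphism $C_\infty:D\to L^I$ respecting the blocks. We have $\kappa\in x+\Z^I$, and $\kappa_i\in p\Z_{(p)}$ by \eqref{close}. Put $y_i=\kappa_{w(i)}/p$. Multiplication by $p$ is injective on $\Z_{(p)}/\Z$, so $y\in x+\Z^I$.

\emph{Step 3: $y$ is a solution.} Put $C_0=A_0^{-1}C_\infty\Phi$. Fix $j$, and form the bundles $E_c$ of \eqref{Ec} from $D_j$, its Hodge filtration, and the $j$th blocks of $y,\kappa,C_0,C_\infty$, with $z=-u/p$.

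The determinant of block $j+1$ of $Z$ has $p\tr\nu^{(j)}$ zeros on $[r/p,r]$. By \eqref{mono} and \eqref{period}, its dominant exponents at $r$ and $r/p$ are $p\tr y^{(j)}$ and $p\tr\kappa^{(j)}$ respectively. Thus $\tr\kappa^{(j)}=\tr y^{(j)}+\tr\nu^{(j)}$. As $\kappa\equiv y\pmod{\Z^I}$, each $E_c$ has degree $0$.

Suppose that $\delta$ is a nonzero section of $E_c(-1)$, and put $\xi=Z\Phi\varphi(\delta)$. On $[r/p,r]$ the only possible poles of $\xi$ are the zeros of $Q_1$. Near these, $\xi=A\varphi(Z\delta)$ is analytic, since $1/p<m/2p$. So $v_t(\xi)$ is concave on $[r/p,r]$. For $t$ near $r$, \eqref{mono} and \eqref{period} give
\[v_t(\xi)=v_{pt}(u^yC_0\delta),\qquad v_{t/p}(\xi)=v_t(u^\kappa C_\infty\delta).\]
The slope of $v_t(\xi)$ is therefore at least $p\ord\delta$ at $r$, and at most $p\deg\delta$ at $r/p$. Concavity gives $\ord\delta\le\deg\delta$, contradicting $\deg\delta<-c\le\ord\delta$.

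Thus $H^0(E_c(-1))=0$ for all $c$. By Proposition~\ref{generic} and (H1), $(y^{(j)},\nu^{(j)},\kappa^{(j)})$ is an LR triple.
\end{proof}

\section{Large weights and the proof of the main theorem}\label{s:large}
When $|\nu|$ is large there are many solutions, and we can choose one which avoids the resonances.

\subsection{Interior points of the Horn cone}
Let $\varpi_k=(1^k,0^{n-k})$, where $1\le k<n$, and write $\|\cdot\|$ for the supremum norm on $\R^n$.

\begin{lem}\label{room}
Let $M>0$ and $\varepsilon=M(2q)^{-n}/8n$. There is a vector $b\in\R^n$, with $(q-1)\tr b=Mk$, such that $(b+\alpha,M\varpi_k,qb+\beta)\in\mathcal H$ whenever $\tr\alpha=\tr\beta$ and $\|\alpha\|,\|\beta\|\le\varepsilon$.
\end{lem}
\begin{proof}
Put $C=M/(2(q-1))$. Let $t_k>\dots>t_n$ be the geometric progression with ratio $1/(2q)$ and sum $C$. Then $t_n\ge4n\varepsilon$. Set $b'=(C,\dots,C,t_k,\dots,t_n)$. All of the inequalities
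\[C>t_k,\qquad qt_k>t_k>qt_{k+1}>\dots>qt_n>t_n\]
hold with a margin of at least $t_n$. Interlacing characterises the spectra of positive rank one perturbations. Taking a direct sum with scalar matrices in the first $k-1$ coordinates, we see that $(b',\frac M2\varpi_k,qb')\in\mathcal H$. This remains true if the first and third vectors are perturbed in coordinates $k,\dots,n$, by vectors of equal trace and of norm at most $2n\varepsilon$.

Carry out the same construction for $n-k$, subtract the entries from $C$, and reverse their order. This gives a vector $b''$ with the same property for the coordinates $1,\dots,k+1$. Put $b=b'+b''$.

Given $(\alpha,\beta)$, assign the coordinates with $i>k$ to $b'$ and the others to $b''$. Transfer $\sum_{i>k}(\alpha_i-\beta_i)$ between the $k$th coordinates of the two parts of $\beta$, so that the traces match in each part. Both perturbations have norm at most $2n\varepsilon$, and we conclude because $\mathcal H$ is a convex cone.
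\end{proof}

\subsection{Avoiding resonances}
Consider the congruence
\begin{equation}\label{det}
\tr x^{(0)}\equiv\sum_{l\ge1}p^{-l}\tr\nu^{(l)}\pmod\Z.
\end{equation}
It follows from condition (1) of Theorem~\ref{main} by taking determinants, and from condition (2) by \eqref{LRbounds}.

\begin{prop}\label{large}
If $m\ge18nf$, $|\nu|>p^{5nf}$ and \eqref{det} holds, then there is a non-resonant solution.
\end{prop}
\begin{proof}
Write $|\nu|=p^\ell$, so that $\ell>5nf\ge10$, and note that $p\ge18n^2f$. After relabelling the blocks cyclically, there is a $k$ with
\[M:=\nu^{(0)}_k-\nu^{(0)}_{k+1}\ge|\nu|/(n^2f).\]
Let $b$ and $\varepsilon$ be as in Lemma~\ref{room}. Since $16n^4f\cdot2^nq^{n+1}\le p^{3nf}/20$, the integer $T=\lceil p^{2\ell/5}\rceil$ satisfies $2nqT\le\varepsilon$.

Let $\mu$ be obtained from $\nu$ by subtracting $M\varpi_k$ in block $0$, and put $\zeta^{(j)}=\sum_{l\ge1}p^{-l}\mu^{(j+l)}$. These vectors are non-increasing, and $p\zeta^{(j-1)}=\zeta^{(j)}+\mu^{(j)}$. By \eqref{det} there is an $\alpha^0$, of trace $0$ and norm at most $n$, with $\zeta^{(0)}+b+\alpha^0\equiv x^{(0)}\pmod{\Z^n}$. For integers $0\le t<T$ put
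\[\alpha=\alpha^0+t(n+1-2i)_i,\qquad y^{(j)}=\zeta^{(j)}+p^j(b+\alpha)\quad(0\le j<f).\]

For $0<j<f$ we have $py^{(j-1)}=y^{(j)}+\nu^{(j)}$, and both summands are non-increasing. So $y\in x+\Z^I$, and the LR condition holds in these blocks. In block $0$ we have
\[py^{(f-1)}=\zeta^{(0)}+\mu^{(0)}+q(b+\alpha),\]
which is congruent to $y^{(0)}$ modulo $\Z^n$ up to order. For $0\le c<1$, the triple $(\fl{y^{(0)}+c},\nu^{(0)},\fl{py^{(f-1)}+c})$ is therefore the sum of $(\zeta^{(0)},\mu^{(0)},\zeta^{(0)}+\mu^{(0)})\in\mathcal H$ and a triple covered by Lemma~\ref{room}, because $qnT+1\le\varepsilon$. By (H2), $y$ is a solution for every $t$.

We claim that $t$ can be chosen so that
\begin{equation}\label{dioph}
v(e)\le|s|+f,\qquad\text{where }s=e+y_i-y_{i'},
\end{equation}
for all $i,i'$ in the same block and all integers $e$ with $0<|e|\le2|\nu|$. This is automatic if $i=i'$ or $|s|\ge\ell$.

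Fix $i\ne i'$ in block $j$, and fix $s$. As $t$ increases by $1$, the integer $e=s-y_i+y_{i'}$ changes by $p^j$ times a fixed unit, where $j<f$. So the $t$ for which \eqref{dioph} fails lie in a single class modulo $p^{\fl{|s|}+2}$. Summing over $s$ and over the at most $n^2f\le p/18$ pairs $(i,i')$, the number of excluded $t$ is at most
\[\frac p{18}\Bigl(\frac{3T}{p^2}+2\ell+2\Bigr).\]
This is less than $T$, since $T\ge p(\ell+1)$. The claim follows.

It remains to check Definition~\ref{nonres}. If $S\le1$, the sum has at most $pS/m$ terms, each at most $f+2\le m/3$. Suppose that $S>1$. For each $i$, the integers $e$ lie in a run of at most $2S$ consecutive integers. If we omit one member of greatest valuation (namely $0$, if it occurs), the valuations of the others sum to at most $2S/(p-1)$, by Legendre's formula. By \eqref{dioph}, the whole sum is thus at most $n(4S+f)\le5nfS\le pS/3$.
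\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $|\nu|\le p^{m/3-2}$. Then (1) implies (2) by Theorem~\ref{nec}, and (2) implies (1) by Lemma~\ref{small} and Theorem~\ref{suff}.

Otherwise $m\ge18nf$ and $|\nu|>p^{6nf-2}\ge p^{5nf}$. Each of (1) and (2) implies \eqref{det}. Conversely, \eqref{det} implies both of them, by Proposition~\ref{large} and Theorem~\ref{suff}.
\end{proof}

\begin{thebibliography}{LLHLM}
\bibitem[Bar]{Bar} R.~Bartlett, \emph{Inertial and Hodge--Tate weights of crystalline representations}, arXiv:1811.10260.
\bibitem[BLHL]{BLHL} R.~Bartlett, B.~V.~Le Hung and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.
\bibitem[Bel]{Bel} P.~Belkale, \emph{Invariant theory of $\GL(n)$ and intersection theory of Grassmannians}, Int. Math. Res. Not. (2004).
\bibitem[Ber02]{Ber02} L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
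\bibitem[Ber08]{Ber08} L.~Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).
\bibitem[BGK]{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.
\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[CEGS]{CEGS} A.~Caraiani, M.~Emerton, T.~Gee and D.~Savitt, \emph{Moduli stacks of two-dimensional Galois representations}, arXiv preprint, 2019.
\bibitem[Dee]{Dee} J.~Dee, \emph{$\Phi$-$\Gamma$ modules for families of Galois representations}, J. Algebra 235 (2001).
\bibitem[EH]{EH} D.~Eisenbud and J.~Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. 74 (1983).
\bibitem[EG]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, 2023.
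\bibitem[FLH]{FLH} T.~Feng and B.~Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.
\bibitem[Ful]{Ful} W.~Fulton, \emph{Eigenvalues, invariant factors, highest weights, and Schubert calculus}, Bull. Amer. Math. Soc. 37 (2000).
\bibitem[GHS]{GHS} T.~Gee, F.~Herzig and D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).
\bibitem[Gin]{Gin} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).
\bibitem[Kat]{Katz} N.~Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).
\bibitem[Kis08]{Kis08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Kis09]{Kis09} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).
\bibitem[Kly]{Kly} A.~Klyachko, \emph{Stable bundles, representation theory and Hermitian operators}, Selecta Math. 4 (1998).
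\bibitem[KT]{KT} A.~Knutson and T.~Tao, \emph{The honeycomb model of $\GL_n(\mathbf C)$ tensor products I}, J. Amer. Math. Soc. 12 (1999).
\bibitem[Lau]{Lau} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).
\bibitem[LLHLM]{LLHLM} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, arXiv:2007.05398.
\bibitem[Pas]{Pas} V.~Pa\v{s}k\=unas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).
\bibitem[Sch]{Sch} A.~Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. 65 (1992).
\end{thebibliography}
\end{document}
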